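\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T2A,OT1]{fontenc}
\DeclareSymbolFont{cyrillic}{T2A}{cmr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrillic}{216}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\ro}{\mathfrak{O}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
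\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ha}{\mathsf{H}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\cyc}{\varepsilon_{\rm cyc}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title[Artin twists of CM elliptic curves]{On the Tate--Shafarevich groups of Artin twists of CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05 (Primary); 11G40 (Secondary)}

\begin{abstract}
We prove an explicit reciprocity law, valid at every prime, for Beilinson--Flach classes attached to newforms of weights two and one. We deduce that if the twist of a CM elliptic curve by an odd $2$-dimensional Artin representation has nonzero central $L$-value, then its whole Tate--Shafarevich group is finite. This removes all the auxiliary hypotheses from a theorem of Castella, and the proof applies to every abelian variety of ${\rm GL}_2$-type. At odd good primes with absolutely irreducible residual representation, we also bound the order of the Selmer group by the $L$-value, and prove a refinement of Mazur--Tate type in arbitrary rank.
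\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A/\Q$ be an elliptic curve, or more generally an abelian variety of ${\rm GL}_2$-type, and let
\[
\varrho:G_\Q\twoheadrightarrow\Gal(F_\varrho/\Q)\hookrightarrow{\rm Aut}_E(V_\varrho)\simeq{\rm GL}_2(E)
\]
be an odd irreducible Artin representation over a number field $E\subseteq\bC$. Write $N_A$ and $N_\varrho$ for the conductors, and $L(A/\Q,\varrho,s)$ for the $L$-function of $H^1(A)\otimes V_\varrho$. Fix a stable lattice $T_\varrho\subseteq V_\varrho$, and for a $\Gal(F_\varrho/\Q)$-module $X$ put $X^\varrho=\Hom_{\cO_E[G_\Q]}(T_\varrho,X\otimes\cO_E)$. Our first result is the finiteness predicted by the equivariant Birch--Swinnerton-Dyer conjecture in analytic rank zero.

\begin{thmA}
If $L(A/\Q,\varrho,1)\neq0$, then $A(F_\varrho)^\varrho$ and $\sha(A/F_\varrho)^\varrho$ are finite. When $A$ is an elliptic curve with complex multiplication, the same holds for even dihedral $\varrho$.
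\end{thmA}

For an elliptic curve with CM by $K$, Castella \cite[Thm.~C]{Cas} gives the finiteness of the $p$-primary part of $\sha(A/F_\varrho)^\varrho$ under the following hypotheses: $p\nmid 6N_AN_\varrho$ splits in $K$, the conductors are coprime, $K$ satisfies the Heegner hypothesis for $N_\varrho$, and $\varrho({\rm Frob}_p)$ has residually distinct eigenvalues. Theorem~A needs none of them. It covers the supersingular primes, the primes $2$ and $3$, and the primes where $A$ or $\varrho$ ramifies, and it shows that the $p$-primary part is zero for almost all $p$.

The assertion on Mordell--Weil groups is due to Bertolini--Darmon--Rotger \cite{BDR} for elliptic curves with $(N_A,N_\varrho)=1$. For curves without CM, the $p$-primary part of $\sha$ is treated in \cite[Thm.~11.7.4]{KLZ} and \cite[Thm.~8.4.1]{LZ}, at good primes satisfying regularity and big image conditions. Burungale--Sangiovanni Vincentelli \cite[Thm.~C]{BSV} recently allowed arbitrary reduction at an odd $p$, for $\varrho$ induced from an imaginary quadratic field in which $p$ splits.

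Our second result is quantitative, and makes no assumption on the analytic rank. Suppose that $A$ is an elliptic curve, let $f$ and $g$ be the newforms attached to $A$ and $\varrho$, and let
\[
\mathscr{D}(s)=L(\psi,2s-1)\sum_{n\geqslant1}a_n(f)a_n(g)n^{-s}
\]
be their Rankin series, where $\psi$ is the product of their characters, taken modulo the product of their levels. This is $L(A/\Q,\varrho,s)$ if $(N_A,N_\varrho)=1$, and in general the two differ by finitely many Euler factors which are finite and nonzero at $s=1$. Put $\Omega_A=\int_{A(\bC)}\overline{\omega}_A\wedge\omega_A$, with $\omega_A$ a N\'eron differential. Let $L/\Q_p$ be a large finite extension containing $E$, with ring of integers $\ro$ and uniformizer $\varpi$, and put $T=T_p(A)\otimes_{\Z_p}\Hom_{\cO_E}(T_\varrho,\ro)$, $V=T[1/p]$ and $\overline{T}=T/\varpi T$. Call a finite abelian $p$-extension $F/\Q$ \emph{admissible} if the primes dividing $pN_AN_\varrho$ split completely in $F$, and ${\rm Frob}_\ell-1$ is invertible on $\overline T$ for every $\ell$ ramified in $F$. In Definition~\ref{def:theta} we attach to $F$ an element $\theta_F\in\ro[\Gal(F/\Q)]$ interpolating the twists of $\mathscr{D}(1)/\Omega_A$.

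\begin{thmB}
Suppose that $p\nmid2N_AN_\varrho$ and that $\overline T$ is absolutely irreducible. Then
\[
{\rm length}_{\ro}\Sel(\Q,V/T)\leqslant{\rm ord}_\varpi\bigl(\mathscr{D}(1)/\Omega_A\bigr).
\]
For every admissible $F$, the element $\theta_F$ lies in the Fitting ideal of $\Sel(F,V/T)^\vee$. In particular it lies in the $r$-th power of the augmentation ideal, where $r$ is the corank of $\Sel(\Q,V/T)$.
\end{thmB}

The last two assertions are analogues of conjectures of Mazur--Tate \cite{MT}. If $A$ has CM by $K$, the hypothesis on $\overline T$ holds as soon as $\varrho\vert_{G_K}$ is residually absolutely irreducible, since inertia at $p$ distinguishes the two constituents of $\overline T\vert_{G_K}$. We prove no lower bound for Selmer groups, so neither the exact Birch--Swinnerton-Dyer formula nor the converse to Theorem~A is obtained here.

In \cite{Cas}, the arithmetic input is the weight one specialization of a reciprocity law for big Heegner points. That requires a Hida family through $g$ and a split prime. We replace it with the following result, in which $f$ is any newform of weight two.

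\begin{thmC}[Theorem~\ref{thm:ERL}]
For every prime $p$ there is an Euler system for $V$ whose image under the dual exponential map is a fixed nonzero vector times the (smoothed) elements $\theta_F$.
\end{thmC}

We close with an outline of the proofs. In Section~\ref{sec:log} we show that the logarithm of the operator $q\,d/dq$ turns $g$ into an overconvergent form, up to an explicit correction; compare the interpolation of Gauss--Manin connections in \cite{AI,GPR}. In Section~\ref{sec:classes} this form is used to realize $\varrho$ in the cohomology of the $\Gamma_1(p^\infty)$-tower. The \v{C}ech construction used there is that of Howe \cite{How} and Pan \cite{Pan}. Theorem~C is proved in Section~\ref{sec:ERL}, by pairing the resulting classes with the elements of Lei--Loeffler--Zerbes \cite{LLZ} and computing on the Tate curve, in the manner of \cite{Kato,Col,BSV}.

The usual Euler system argument needs an element of $G_{\Q(\mu_{p^\infty})}$ with one-dimensional coinvariants on $V$. There is none, for any $p$, when $A$ has CM by $K$ and $\det\varrho$ is the quadratic character of $K$. Section~\ref{sec:descent} uses instead the vanishing of tame heights on universal norms, together with ultrafilter patching as in \cite{Swe}. The auxiliary primes are of the kind considered in \cite{KN}. Euler systems without a big image hypothesis are also studied in the recent preprint \cite{HR}; we do not use its results.

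\medskip
\noindent\emph{Notation.}
Fix a prime $p$ and an isomorphism $\bC\simeq\overline{\Q}_p$. We write $\cyc$ for the cyclotomic character, $\log$ for the $p$-adic logarithm, and $\sigma_a$ for the automorphism $\zeta\mapsto\zeta^a$ of a cyclotomic field. From now on $f$ and $g$ are arbitrary cuspidal newforms of weights $2$ and $1$, levels $N_f$ and $N_g$, and characters $\varepsilon_f$ and $\varepsilon_g$. Put $N_0=N_fN_g$, and let $f^*,g^*$ be the conjugate newforms. On the Galois representations $V_f$ and $V_g$, a geometric Frobenius at $\ell\nmid pN_0$ has trace $a_\ell(f)$ and $a_\ell(g)$. Put
\[
V=V_f^*\otimes V_g^*,\qquad T=T_f^*\otimes T_g^*,\qquad V'=V^*(1),\qquad T'=T^*(1),
\]
where $T_f^*$ is the image of $H^1(Y_1(N_f)_{\overline\Q},\ro(1))$ and $T_g^*$ is any stable lattice. Selmer groups are those of Bloch--Kato \cite{BK}, and an abelian Galois group acts on a Pontryagin dual by $(\sigma\phi)(x)=\phi(\sigma x)$. The field $L$ is enlarged whenever convenient; we take it Galois over $\Q_p$ and such that $G_L$ acts trivially on $V_g$. The curve $Y_1(M)/\Q$ classifies elliptic curves $\cE$ with a point $P$ of order $M$, and is uniformized by $\tau\mapsto(\bC/(\Z\tau+\Z),1/M)$.

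\section{Overconvergent forms of weight one}\label{sec:log}

Fix a multiple $N=N'p^s$ of $p^2N_0$, with $p\nmid N'$ and $N'\geqslant5$. If $p\nmid N_0$ we take $N'=N_0$. Write $a_n=a_n(g)$, and let $g^\flat=\sum_{p\nmid n}a_nq^n$, a cusp form of level $N$.

\subsection{Modified Serre derivatives}

Let $\Ha\in1+pq\Z_p[[q]]$ be the Eisenstein series of level one and weight $w$, where $w=p-1$ if $p\geqslant5$ and $w=4$ otherwise. Put $\vartheta=q\,d/dq$ and
\[
X=-\vartheta\Ha/(w\Ha)\in p\Z_p[[q]],\qquad Q=\vartheta X+X^2,\qquad\partial h=\vartheta h+kXh\quad(h\textrm{ of weight }k).
\]
Then $Q$ and $\partial h$ are meromorphic modular forms of weights $4$ and $k+2$, and the only poles introduced are at the zeros of $\Ha$. Following \cite{Zag}, define forms $g_m$ of weight $1+2m$ by
\[
g_0=g,\qquad g_{m+1}=\partial g_m-m^2Qg_{m-1}.
\]
They vanish at the cusps and have character $\varepsilon_g$. Let $\cL$ be the operator $\frac{d}{dx}\,x\,\frac{d}{dx}$.

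\begin{lem}\label{lem:gm}
We have $g_m=\sum_na_nq^n\,(e^{X\cL}x^m)\vert_{x=n}$.
\end{lem}

\begin{proof}
The polynomials $p_m=e^{X\cL}x^m=\sum_j\binom mj^2j!\,X^jx^{m-j}$ satisfy
\[
dp_m/dX=m^2p_{m-1},\qquad xp_m=p_{m+1}-(2m+1)Xp_m+m^2X^2p_{m-1}.
\]
Applying $\vartheta$ to $\sum_na_nq^np_m(n)$ therefore gives the recursion defining $g_m$.
\end{proof}

\subsection{The logarithm of $\vartheta$}

Let $Z\subseteq X_1(N)_L^{\rm an}$ be the component of the ordinary locus containing the cusp $\infty$, on which $N'P$ lies in the formal group. For small $v>0$, let $Z_v$ be the component of $\{\vert\Ha\vert\geqslant p^{-v}\}$ containing $Z$. We measure a form $h$ of weight $k$ by the supremum of $\vert h^w/\Ha^k\vert^{1/w}$. The reduction of $Z$ is an irreducible Igusa curve, so on $Z$ this is the supremum norm of the $q$-expansion.

\begin{prop}\label{prop:log}
For some $v>0$ there is a cusp form $\Phi_0$ on $Z_v$, of weight one and character $\varepsilon_g$, with $q$-expansion
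\[
\Phi_0=\sum_{p\nmid n}a_n\log(n)q^n-\frac2w\,g^\flat\log\Ha.
\]
\end{prop}

\begin{proof}
On $\{\vert y^2-y\vert<1\}$ consider the analytic function equal to $\log y$ for $\vert y-1\vert<1$ and to $0$ for $\vert y\vert<1$. Write it as $\sum_iP_i(y)$, where $P_i=(\alpha_i+\beta_iy)(y^2-y)^i$ and $\alpha_i,\beta_i\in\Q_p$ grow subexponentially. For a polynomial $P=\sum_jc_jy^j$ put $g[P]=\sum_jc_j\Ha^{-2j}g_{wj}$. This has weight one, and by Lemma~\ref{lem:gm}
\[
g[P]=\sum_na_nq^n\,\bigl(e^{X\cL}P(\Ha^{-2}x^w)\bigr)\vert_{x=n}.
\]

Let $\rho=p^{-1/3}$. Consider functions of $x$, with coefficients in $\Z_p[[q]][1/p]$, which are analytic on the closed discs of radius $\rho$ centred in $\Z_p$. For the Gauss norm, the operator
\[
\frac{X^j\cL^j}{j!}=j!\,X^j\cdot\frac1{j!}\frac{d^j}{dx^j}\circ x^j\circ\frac1{j!}\frac{d^j}{dx^j}
\]
has norm at most $p^{-j}\rho^{-2j}=\rho^j$, so $e^{X\cL}$ has norm at most $1$. The function $y=\Ha^{-2}x^w$ satisfies $\Vert y^2-y\Vert\leqslant\rho$. Hence $\Vert g[P_i]\Vert_Z=O(\rho^{i/2})$. Since $\cL$ kills $\log x$ and the constants, $\Phi_0=w^{-1}\sum_ig[P_i]$ has the stated $q$-expansion.

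Fix a small $v_0>0$. On the finite \'etale cover of $Z_{v_0}$ where $\omega$ is trivialized by $\Ha^{1/w}$, the operator $\partial$ becomes a continuous derivation of an affinoid algebra, independent of the weight. Thus $\Vert g_m\Vert_{Z_{v_0}}$ and $\Vert g[P_i]\Vert_{Z_{v_0}}$ grow at most exponentially. The three circles inequality on the annuli making up $Z_{v_0}\smallsetminus Z$ gives $\Vert h\Vert_{Z_v}\leqslant\Vert h\Vert_Z^{1-v/v_0}\Vert h\Vert_{Z_{v_0}}^{v/v_0}$. So the series converges on $Z_v$ for $v$ small enough.
\end{proof}

\section{\'Etale classes of weight one}\label{sec:classes}

\subsection{Completed cohomology}

Consider the tower of curves $Y(N',p^r)/\Q$ whose limit classifies $(\cE,P',v_1,v_2)$, with $P'$ a point of order $N'$ and $(v_1,v_2)$ a basis of $T_p\cE$. It maps to $Y_1(N)$, the point $P$ being determined by $p^sP=P'$ and $N'P=v_1\bmod p^s$. Put
\[
\tH=\Bigl(\varprojlim_n\varinjlim_rH^1_c(Y(N',p^r)_{\overline\Q},\ro/p^n)\Bigr)[1/p].
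\]
This Banach space has commuting actions of $G_\Q$, of ${\rm GL}_2(\Z_p)$, of the operators $T_\ell$ for $\ell\nmid N$, and of the operators $\langle d\rangle$, for $d\in(\Z/N'\Z)^\times\times\Z_p^\times$, which multiply the level structure by $d$. A geometric Frobenius at $\ell$ is a root of $Y^2-T_\ell Y+\ell\langle\ell\rangle$. Let $\cM\subseteq{\rm GL}_2(\Z_p)$ be the stabilizer of $v_1$, and let $\gamma_s$ be the element $(v_1,v_2)\mapsto(v_1+p^sv_2,v_2)$.

Let $\cX$ be the compactified perfectoid curve over $\bC_p$ attached to the tower, and $\cI\subseteq\cO_\cX$ the ideal of the cusps. We use the following results of Scholze \cite[\S III.3, Thm.~IV.2.1]{Sch15}; see also \cite{How}.
\begin{itemize}
\item The images $e_1,e_2$ of $v_1,v_2$ under the Hodge--Tate map generate $\omega$ on $\cX$. A rank one point has $e_1=0$ exactly when it lies over the ordinary locus and $v_1$ is in the Tate module of the formal group.
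\item We have $H^0(\cX,\cI)=0$, and the inclusion of the constants in the structure sheaf induces an equivariant isomorphism $\tH\widehat\otimes_L\bC_p\simeq H^1(\cX,\cI)$, which is an almost isomorphism on integral structures.
\end{itemize}

\subsection{A \v{C}ech class}

For $\nu\geqslant1$ put $\cX_1=\{\vert e_1\vert\geqslant\vert p^\nu e_2\vert\}$ and $\cX_2=\{\vert e_1\vert\leqslant\vert p^\nu e_2\vert\}$. Where $e_1=0$, the section $e_2^{p-1}$ reduces to the Hasse invariant, so $e_2^w\equiv\Ha\pmod p$. By compactness of the constructible topology we may fix $\nu$ so large that $\cX_2$ maps into $Z_v$ and $\vert e_2^w/\Ha-1\vert\leqslant p^{-1/2}$ on $\cX_2$. Define a cuspidal section of $\omega$ over $\cX_2$ by
\[
\Phi=\Phi_0-\frac2w\,g^\flat\log(e_2^w/\Ha),
\]
and let $x\in\tH\widehat\otimes_L\bC_p$ be the \v{C}ech class of $\Phi/e_1\in\cI(\cX_1\cap\cX_2)$.

\begin{prop}\label{prop:x}
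The class $x$ lies in $\tH$, and $W=L[G_\Q]x$ is a finite direct sum of copies of $V_g$. After increasing $s$, every $y\in W$ has the following properties:
\begin{enumerate}
\item $y$ is fixed by $\cM$;
\item $T_\ell y=a_\ell y$ for $\ell\nmid N$, and $\langle d\rangle y=\varepsilon_g(d)d_p^{-1}y$;
\item $\Vert(\gamma_s-1)^ny\Vert=O(p^{-2n})$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove (1)--(3) for $x$. If $\gamma\in\cM$ sends $e_2$ to $de_2+be_1$, then
\begin{equation}\label{eq:cocycle}
(\gamma-1)\frac{\Phi}{e_1}=-2\log(d)\,\frac{g^\flat}{e_1}-2\,\frac{g^\flat}{e_1}\log\Bigl(1+\frac{be_1}{de_2}\Bigr).
\end{equation}
The first term lies in $\cI(\cX_1)$ and the second in $\cI(\cX_2)$, which gives (1). Similarly $\langle d\rangle\Phi=\varepsilon_g(d)(\Phi-2\log(d_p)g^\flat)$ gives the second half of (2).

Given an $\ell$-isogeny $\cE\to\cE/D$, transport forms from $\cE/D$ to $\cE$ using the dual isogeny, and indicate this by a subscript $D$. The $e_i$ are preserved, and $h\mapsto\sum_Dh_D$ is the usual $T_\ell$ in weight one. Thus
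\[
(T_\ell-a_\ell)\Phi=(T_\ell-a_\ell)\Phi_0-\frac2w\sum_Dg^\flat_D\log(\Ha/\Ha_D)
\]
comes from $Z_v$, and can be computed on $q$-expansions. We have $\Ha_D=\Ha(q^\ell)$ for $D=\mu_\ell$, and $\Ha_D=\ell^{-w}\Ha(\zeta q^{1/\ell})$ for the other $D$. The result is
\[
\log(\ell)\sum_{p\nmid n}\bigl(a_{n\ell}-\varepsilon_g(\ell)a_{n/\ell}\bigr)q^n-2\log(\ell)\sum_{p\nmid n}a_{n\ell}q^n=-a_\ell\log(\ell)\,g^\flat.
\]
Since $g^\flat/e_1\in\cI(\cX_1)$, this completes the proof of (2). For $s\geqslant\nu+2$, the element $\gamma_s$ preserves $\cX_1$, $\cX_2$ and $\Phi$, and (3) follows from
\[
(\gamma_s-1)^n\frac1{e_1}=\frac{n!\,(-p^se_2)^n}{\prod_{i=0}^n(e_1+ip^se_2)}.
\]

Let $\tH[g]\subseteq\tH$ be the closed subspace defined by (2). Expanding in a Banach basis of $\bC_p$ over $L$ shows that $x\in\tH[g]\widehat\otimes_L\bC_p$. By Chebotarev's theorem, each $\sigma\in G_\Q$ satisfies on $\tH[g]$ its characteristic polynomial on $V_g$. As $V_g$ is absolutely irreducible, \cite{BLR} shows that $\tH[g]$ is a direct sum of copies of $V_g$. In particular $G_L$ acts trivially on it. But $\Phi/e_1$ is defined over $L$, so $x$ is fixed by $G_L$, and hence $x\in\tH[g]$ because $\bC_p^{G_L}=L$. Finally, (1)--(3) are preserved by $L[G_\Q]$.
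\end{proof}

We shall see in Proposition~\ref{prop:G} that $x\neq0$.

\section{Explicit reciprocity law}\label{sec:ERL}

Fix an integer $c>1$ prime to $6N$ with $c\equiv1\pmod{N_0}$. Take $s$ so large that Proposition~\ref{prop:x} applies and $N>c$. In this section $M=M'p^s$ denotes a multiple of $N$ with $p\nmid M'$, and the signs $\pm$ depend only on conventions.

Let $\cY_M$ be the tower $(Y_1(Mp^r))_r$. Its cohomology is defined by the same limits as $\tH$. A point $(\cE,(P_r)_r)$ of $\cY_M$ determines the element $(M'P_r)_r$ of $T_p\cE$, whose Hodge--Tate image we denote by $e$. Since $H^0_c$ vanishes, the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:descent}
H^1_c(\cY_{N,L},L)=\tH^{\cM\times G_L}\supseteq W,\qquad H^1_c(\cY_{N,\Q},V_g^*)=\Hom_{G_\Q}(V_g,\tH^{\cM}).
\end{equation}

\subsection{Restriction to the Tate curve}

\begin{defn}
A \emph{Tate circle} of level $M$ is an affinoid $U=\{\vert\xi\vert=\rho\}$, with $0<\rho<1$, over a finite extension $L'/L$, together with a map to $Y_1(M)$ classifying a pair $(\mathbf{G}_m/q^\Z,t_0)$ with
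\[
q=\zeta_1\xi^h,\qquad t_0=\zeta_2\xi^\beta.
\]
Here $\zeta_1,\zeta_2$ are roots of unity of order prime to $p$, $h>0$, ${\rm ord}_p(h)=s$ and $p\nmid\beta$. A class $y\in H^1(\cY_{M,L'},L)$ has \emph{invariant} $G\in H^0(U,\omega)$ along $U$ if
\[
y=(G/e)\log\cyc\quad\textrm{in }H^1_{\textrm{pro\'et}}(\cY_M\times_{Y_1(M)}U,\widehat\cO).
\]
\end{defn}

The preimage $U_r$ of $U$ in $Y_1(Mp^r)$ has $p^r$ components, given by $P_r^{p^r}=q^bt_0$ with $0\leqslant b<p^r$. Above the component $b$ we have
\begin{equation}\label{eq:e}
e\equiv\pm M(b+\beta/h)\,dt/t\pmod{p^r},
\end{equation}
so $e$ is a unit multiple of $dt/t$. Let $U_\infty$ be obtained from $U$ by adjoining $\xi^{1/p^\infty}$. The diamond operators identify the preimage of $U$ in $\cY_M$ with $(1+p^s\Z_p)\times U_\infty$. The space $\widetilde U=U_{\infty,\bC_p}$ is affinoid perfectoid, and its ring $R$ consists of convergent series $\sum_{\alpha\in\Z[1/p]}r_\alpha\xi^\alpha$. By Tate's theorem \cite{Tate}, every element of $H^1(U_\infty,\widehat\cO)=H^1(L',R)$ is uniquely $\log\cyc$ times such a series with coefficients in $L'$.

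In particular the invariant is unique when it exists. A quasi-isogeny of degree prime to $p$ carries a Tate circle to a Tate circle, after extracting a root of $\xi$ of order prime to $p$. So invariants are compatible with pullback by the maps of modular curves which such quasi-isogenies define.

\begin{lem}\label{lem:inv}
Every $y\in W$ has an invariant along every Tate circle of level $N$.
\end{lem}

\begin{proof}
The group $1+p^s\Z_p$ acts on $y$ and on $1/e$ by the same character. It is therefore enough to show that the series attached to $y\vert_{U_\infty}$ lies in the ring $R_0\subseteq R$ of series with integral exponents.

Let $\pi$ be the fundamental group of $\widetilde U$, and $\overline R$ the completed ring of its universal pro-finite-\'etale cover. Put $\mathcal{P}=\{\phi\in\overline R:(\delta-1)\phi\in L\textrm{ for all }\delta\in\pi\}$. By almost purity, $H^1(\pi,\overline R{}^+)$ is killed by $p$. Hence there is an exact sequence of Banach spaces
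\[
0\longrightarrow R/R_0\longrightarrow\mathcal{P}/R_0\longrightarrow\Hom_{\rm cts}(\pi,L)\longrightarrow0,
\]
with an isometric action of $\Gal(\widetilde U/U)=\Z_p(1)\rtimes G_{L'}$. If $\phi$ lifts $y\vert_\pi$, then the image of $y$ in $H^1(L',R/R_0)$ is represented by $\delta\mapsto-(\delta-1)\phi$. So we must find a lift in $\mathcal{P}/R_0$ fixed by $G_{L'}$.

Map $\widetilde U$ to $\cX$ by taking for $v_2$ a generator of $T_p\mathbf{G}_m$. A suitable generator $\gamma$ of $\Z_p(1)$ then acts through $\gamma_s$. By Proposition~\ref{prop:x}(3) we can choose lifts $\phi_n$ of $(\gamma-1)^ny\vert_\pi$ of norm $O(p^{-2n})$. On $R/R_0$ the operator $\gamma-1$ has an inverse of norm at most $p$, since $\gamma$ multiplies each $\xi^\alpha$ with $\alpha\notin\Z$ by a nontrivial root of unity. Thus
\[
\phi=\phi_0-\sum_{n\geqslant0}(\gamma-1)^{-n-1}\bigl((\gamma-1)\phi_n-\phi_{n+1}\bigr)
\]
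is a lift satisfying $\Vert(\gamma-1)^n\phi\Vert=O(p^{-2n})$, and it is the only one. This condition does not depend on the generator $\gamma$, so $\phi$ is fixed by $G_{L'}$.
\end{proof}

\subsection{Cup products with Siegel units}

Let ${}_c\Theta$ be Kato's function on an elliptic curve $\cE$, with divisor $c^2(0)-\cE[c]$. It is compatible with norms under isogenies of degree prime to $c$ \cite[Prop.~1.3]{Kato}, and on the Tate curve it is
\begin{equation}\label{eq:Theta}
{}_c\Theta(q,t)=q^{(c^2-1)/12}(-t)^{(c-c^2)/2}\frac{\eta(t)^{c^2}}{\eta(t^c)},\qquad\eta(t)=\prod_{n\geqslant0}(1-q^nt)\prod_{n\geqslant1}(1-q^n/t).
\end{equation}
The units $u_r={}_c\Theta(P_r)$ on $Y_1(Mp^r)$ are norm compatible. The value at $P$ of the relative differential $\dlog{}_c\Theta$ is a modular form ${}_cE_M$ of weight one over $\Z[1/M]$. By \cite[\S3]{Kato} it equals $c^2E_{1/M}-cE_{c/M}$, where $E_\alpha$ is the Hecke regularization of $(2\pi i)^{-1}\sum_{j,n}(j\tau+n+\alpha)^{-1}$.

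For a smooth affinoid curve $U/\bC_p$ there is a natural isomorphism $H^1(U,\widehat\cO(1))\simeq\Omega^1(U)$, sending the Kummer class of a unit $u$ to $\dlog u$ \cite[Prop.~3.23, Lem.~3.24]{Sch12}. It induces a map
\[
{\rm HT}:H^1(Y_1(M)_{\bC_p},\Q_p(1))\otimes\bC_p\longrightarrow M_2(\Gamma_1(M),\bC_p),
\]
which is the projection to the weight zero part of the Hodge--Tate decomposition \cite{Fal}.

For $y\in H^1(\cY_{M,L'},\ro)$ and $r$ large, the trace of $y\cup u_r$ in $H^2(Y_1(M)_{L'},\ro/p^n(1))$ is independent of $r$. As $Y_1(M)$ is affine, these traces define a class
\[
z(y)\in H^1\bigl(L',H^1(Y_1(M)_{\bC_p},\ro(1))\bigr).
\]
Define a form $\omega(y)$ of weight two by ${\rm HT}(z(y))=\omega(y)\log\cyc$, and extend by linearity to coefficients in $L$.

\begin{prop}\label{prop:local}
If $y$ has invariant $G$ along a Tate circle $U$ of level $M$, then
\[
\omega(y)\vert_U=\pm M^{-1}\,G\cdot{}_cE_M.
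\]
\end{prop}

\begin{proof}
Trivialize $\omega$ by $dt/t$, and scale $y$ so that $y$ and $G$ are integral. Let $G_r$ be the function on $U_r$ equal to $\pm G/(M(b+\beta/h))$ on the component $b$. By (\ref{eq:e}), $G_r\equiv G/e\pmod{p^r}$. In this proof, ``up to bounded error'' means after multiplication by a power of $p$ independent of $n$ and $r$.

The preimage of $U$ in $\cY_M$ is quasi-compact. So for each $n$ and all large $r$ we have $y=G_r\log\cyc$ in $H^1(U_r,\cO^+/p^n)$, up to bounded error. The projection formula and the Hochschild--Serre spectral sequence then give, up to bounded error,
\[
z(y)\vert_U=\pm\log\cyc\cdot{\rm Tr}_{U_r/U}(G_r\cup u_r)\quad\textrm{in }H^1\bigl(L',H^1(U_{\bC_p},\cO^+/p^n(1))\bigr).
\]
Up to bounded error, $H^1(U_{\bC_p},\cO^+/p^n(1))$ is $(\cO^+(U_{\bC_p})/p^n)\,d\xi/\xi$ by \cite[Lem.~5.5]{Sch13}, and Tate's theorem holds for $\cO_{\bC_p}$. Letting $n$ grow, we find that $\omega(y)\vert_U$ is the limit of $\pm{\rm Tr}_{U_r/U}(G_r\dlog u_r)$.

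The norm of $u_r$ from the component $b$ is ${}_c\Theta(q^{p^r},q^bt_0)$, by norm compatibility for the isogeny $t\mapsto t^{p^r}$. Its logarithmic differential along $U$ is
\[
\Bigl(p^r\,q\frac{\partial}{\partial q}\log{}_c\Theta+\Bigl(b+\frac\beta h\Bigr)t\frac{\partial}{\partial t}\log{}_c\Theta\Bigr)(q^{p^r},q^bt_0)\,\frac{dq}q.
\]
Both partial derivatives have absolute value at most $1$, by (\ref{eq:Theta}). Therefore
\[
{\rm Tr}_{U_r/U}(G_r\dlog u_r)\equiv\pm\frac GM\sum_{b=0}^{p^r-1}\Bigl(t\frac{\partial}{\partial t}\log{}_c\Theta\Bigr)(q^{p^r},q^bt_0)\,\frac{dq}q\pmod{p^r}.
\]
By norm compatibility for $\mathbf{G}_m/q^{p^r\Z}\to\mathbf{G}_m/q^\Z$, the sum is ${}_cE_M$.
\end{proof}

\begin{prop}\label{prop:G}
There is a linear map $y\mapsto G(y)$ from $W$ to the span of the forms $g(d\tau)$, $d\mid N/N_g$, such that $y$ has invariant $G(y)$ along every Tate circle of level $N$. Moreover $G(x)=\pm2g^\flat$.
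\end{prop}

\begin{proof}
By (\ref{eq:Theta}), the form ${}_cE_M$ has constant term $(c-c^2)/2\neq0$ at any cusp where $\vert q\vert<\vert t_0\vert^c<1$. In particular ${}_cE_N\neq0$. By Lemma~\ref{lem:inv} and Proposition~\ref{prop:local}, the meromorphic form $G(y)=\pm N\omega(y)/{}_cE_N$ is the invariant of $y$ along every Tate circle.

Let $\ell\nmid cN$ be prime. Applying Proposition~\ref{prop:local} to the pullback of $y$ to $\cY_{N\ell}$, we see that $G(y)\cdot{}_cE_{N\ell}$ is holomorphic on $X_1(N\ell)$. Given a point of $X_1(N)$, for large $\ell$ there is a point above it where ${}_cE_{N\ell}\neq0$. At a cusp this follows from the constant term just computed, and elsewhere from the fact that $\dlog{}_c\Theta$ has finitely many zeros on each elliptic curve. So $G(y)$ is holomorphic. By Proposition~\ref{prop:x}(2) and the compatibility of invariants with isogenies, it has character $\varepsilon_g$ and $T_\ell$-eigenvalues $a_\ell$. The first claim now follows from the theory of newforms.

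By (\ref{eq:descent}), $x$ is the class of an $L$-torsor on the compactification of $\cY_{N,L}$, trivialized at the cusps. Pull it back to $\cX$ and push it out to an $\cI$-torsor. The result carries an action of $\cM\times G_L$. By the definition of $x$, it has sections $s_i$ over $\cX_i$ with $s_2-s_1=\Phi/e_1$. For $\gamma\in\cM\times G_L$ write (\ref{eq:cocycle}) as $c_2(\gamma)-c_1(\gamma)$, where $c_i(\gamma)\in\cI(\cX_i)$ and $c_1(\gamma)=2\log(d)g^\flat/e_1$. The functions $(\gamma-1)s_i-c_i(\gamma)$ glue to a global section of $\cI$, so they vanish. Now $\widetilde U$ maps into $\cX_1$, and on $\Gal(\widetilde U/U_\infty)=G_{L'}$ we have $d=\cyc^{\pm1}$. Hence $x\vert_{U_\infty}$ is represented by $\pm2(g^\flat/e)\log\cyc$.
\end{proof}

\subsection{Beilinson--Flach classes}

For $G$ in the span of the forms $g(d\tau)$, put
\[
\delta(G)=\sum_{n\mid N^\infty}a_n(f)a_n(G)n^{-1}.
\]
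This converges in $\bC$. For $G=g$ its Euler factor at $\ell$ is $(1-\psi(\ell)/\ell)\prod(1-\alpha\alpha'/\ell)^{-1}$, where $\alpha$ and $\alpha'$ run over the Hecke parameters of $f$ and $g$, and $\vert\alpha\alpha'\vert\leqslant\ell^{1/2}$. So $\delta(g)$ and $\delta(g^\flat)$ are nonzero. By Propositions~\ref{prop:x} and~\ref{prop:G} we can choose a $G_\Q$-map $\jmath:V_g\to W$ such that
\begin{equation}\label{eq:nonzero}
\delta\circ G\circ\jmath\neq0.
\end{equation}
After scaling, (\ref{eq:descent}) turns $\jmath$ into a class $\mathbf{y}\in H^1_c(\cY_{N,\Q},T_g^*)$.

Let $m$ be squarefree and prime to $cN$, and let $a\in(\Z/m\Z)^\times$. The map $\tau\mapsto\tau+a/m$ defines a morphism $\pi_a:\cY_{m^2N}\to\cY_N$ over $\Q(\mu_m)$. It is given by an $m$-isogeny followed by the inverse of an $m$-isogeny, and it is the conjugate of $\pi_1$ by $\sigma_a^{-1}$; see \cite[\S2.7]{LLZ}. Form $z(\pi_1^*\mathbf{y})$ over $\Q(\mu_m)$, take its trace to level $N_f$, and project to $T_f^*$. This gives
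\[
z_m\in H^1(\Q(\mu_m),T).
\]
For an abelian field $F$ of conductor $m$, let $z_F$ be the corestriction of $z_m$ to $F$. These classes are unramified outside $mN$, as is any class in $H^1(F,T)$, because $V$ is pure of weight $-1$.

\begin{lem}\label{lem:norm}
Let $\ell\nmid cmN$ be prime, and let $P_\ell(Y)=\det(1-Y\,{\rm Frob}_\ell\mid V)$ for an arithmetic Frobenius. The corestriction of $z_{m\ell}$ to $\Q(\mu_m)$ is $Q_\ell(\sigma_\ell)z_m$, where
\[
Q_\ell(\sigma)=\sigma\bigl((\ell-1)(1-\psi(\ell)\ell^{-1}\sigma^{-2})-\ell P_\ell(\ell^{-1}\sigma^{-1})\bigr).
\]
In particular $Q_\ell(1)\equiv-P_\ell(1)\pmod{\ell-1}$.
\end{lem}

\begin{proof}
The element ${}_c\Xi_{m,Np^r,1}\in{\rm CH}^2(Y_1(Np^r)^2_{\Q(\mu_m)},1)$ of \cite[\S2.7]{LLZ} is the push-forward of $u_r$ along $\tau\mapsto(\tau,\tau+1/m)$. So $z_m\bmod p^n$ is obtained, for large $r$, by letting its \'etale class act as a correspondence on the compactly supported class $\mathbf{y}$. By \cite[Thm.~3.4.1]{LLZ}, the norm of ${}_c\Xi_{m\ell,Np^r,1}$ is the image of ${}_c\Xi_{m,Np^r,1}$ under
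\[
-\sigma_\ell+(\mathsf{T},\mathsf{T})+\bigl((\ell+1)(\mathsf{S},\mathsf{S})-(\mathsf{S},\mathsf{T}^2)-(\mathsf{T}^2,\mathsf{S})\bigr)\sigma_\ell^{-1}+(\mathsf{ST},\mathsf{ST})\sigma_\ell^{-2}-\ell(\mathsf{S}^2,\mathsf{S}^2)\sigma_\ell^{-3},
\]
where $\mathsf{T}$ and $\mathsf{S}$ are the transposes of $T_\ell$ and $\langle\ell\rangle$. Substitute $a_\ell(f),\varepsilon_f(\ell)$ for these in the first factor, and $a_\ell(g),\varepsilon_g(\ell)/\ell$ in the second.
\end{proof}

\subsection{The reciprocity law}

For a form $h$ of weight two and level $M$, with $N_f\mid M$, put
\[
\lambda_M(h)=\frac1\Omega\int_{Y_1(M)(\bC)}\overline{f^*\,dq/q}\wedge h\,dq/q.
\]
Here $\Omega\in\bC^\times$ is any period for which $\lambda_{N_f}$ is defined over $\overline\Q$. Note that $\lambda_M=\lambda_{N_f}\circ{\rm Tr}$.

\begin{defn}\label{def:theta}
For an abelian field $F$ of conductor $m$ prime to $N_0$, set
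\[
\theta_F=\frac1{m^2N_0}\sum_{a\in(\Z/m\Z)^\times}\lambda_{m^2N_0}\bigl(g(\tau+a/m)\,E_{1/m^2N_0}\bigr)\,\sigma_a\in\overline\Q[\Gal(F/\Q)].
\]
\end{defn}

The map $\lambda_{N_f}\circ{\rm HT}$ identifies the weight zero part of $V_f^*\otimes_L\bC_p$ with $\bC_p$. Dividing by $\log\cyc$, we obtain the dual exponential map in the form
\[
\exp^*:H^1(\Q_p,V)\longrightarrow H^1(\Q_p,V\otimes_{\Q_p}\bC_p)=H^1(L,V\otimes_L\bC_p)\simeq V_g^*.
\]
The Hodge--Tate weights of $V$ are $0$ and $1$, so its kernel is $H^1_g(\Q_p,V)$. This equals $H^1_f(\Q_p,V)$, since $V$ is a direct summand of the Tate module of an abelian variety \cite[\S\S3.8, 3.11]{BK}.

\begin{thm}\label{thm:ERL}
There is a nonzero $u\in V_g^*$ with the following property. If $F$ is an abelian field of squarefree conductor prime to $c$, in which all primes dividing $N$ split completely, then
\[
\sum_{\sigma\in\Gal(F/\Q)}\exp^*({\rm res}_p(\sigma z_F))\,\sigma^{-1}=u\otimes(c^2-c\sigma_c^2)\,\theta_F.
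\]
Moreover $\theta_\Q=\mathscr{D}(1)/\Omega$.
\end{thm}

\begin{proof}
Let $m$ be the conductor of $F$ and $M=m^2N$. Take $y\in V_g$ and put $G=G(\jmath y)$. The class $\pi_a^*\jmath y$ has invariant $G(\tau+a/m)$. By Proposition~\ref{prop:local}, the left-hand side, evaluated at $y$ and at a character $\chi$ of $\Gal(F/\Q)$, is $\pm M^{-1}\lambda_M(G^\chi\cdot{}_cE_M)$, where
\[
G^\chi=\sum_a\chi(a)G(\tau+a/m)=\sum_n\mathfrak{g}(\chi,n)a_n(G)q^n,\qquad\mathfrak{g}(\chi,n)=\sum_a\chi(a)e^{2\pi ian/m}.
\]
The form $G^\chi$ has character $\varepsilon_g\chi^{-2}$. Rankin's unfolding \cite[\S2]{Shi} gives
\begin{equation}\label{eq:rankin}
M^{-1}\lambda_M(G^\chi E_{1/M})=\frac1\Omega\Bigl[L^{(M)}(\psi\chi^{-2},2s-1)\sum_n\mathfrak{g}(\chi,n)a_n(f)a_n(G)n^{-s}\Bigr]_{s=1},
\end{equation}
where $L^{(M)}$ omits the Euler factors at $M$. Replacing $E_{1/M}$ by ${}_cE_M$ multiplies this by $c^2-c\chi(c)^2$. The same formula with $g$ and $m^2N_0$ in place of $G$ and $M$ computes $\chi(\theta_F)$, and in particular $\theta_\Q$.

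If $n=n_1n_2$ with $n_1\mid N^\infty$ and $(n_2,N)=1$, then $a_n(G)=a_{n_1}(G)a_{n_2}(g)$. Also $\mathfrak{g}(\chi,n)=\mathfrak{g}(\chi,n_2)$, because $\chi(n_1)=1$. Comparing the two instances of (\ref{eq:rankin}) proves the theorem with
\[
u(y)=\pm\frac{\delta(G(\jmath y))}{\delta(g)}\prod_{\ell\mid N,\ \ell\nmid N_0}(1-\psi(\ell)/\ell),
\]
which is nonzero by (\ref{eq:nonzero}).
\end{proof}

Call $\Omega$ \emph{$p$-integral} if $\lambda_{N_f}$ takes $p$-integral values on $p$-integral cusp forms.

\begin{lem}\label{lem:integral}
Suppose that $p\nmid2N_0$, that $c\equiv-1\pmod p$, and that $\Omega$ is $p$-integral. If $F$ is a $p$-extension as in Theorem~\ref{thm:ERL}, then $c^2-c\sigma_c^2$ is a unit of $\ro[\Gal(F/\Q)]$, and $\theta_F$ lies in this ring.
\end{lem}

\begin{proof}
The ring is local and $c^2-c\equiv2\pmod p$. The element $(c^2-c\sigma_c^2)\theta_F$ is given by Definition~\ref{def:theta} with ${}_cE_{m^2N_0}$ as the Eisenstein series. The cusp forms $g(\tau+a/m)\cdot{}_cE_{m^2N_0}$ are integral away from $mN_0$, hence so are their traces to level $N_f$. The coefficients lie in $L$ by Theorem~\ref{thm:ERL}.
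\end{proof}

\section{Bounding Selmer groups}\label{sec:descent}

\subsection{Universal norms}

Let $\Sigma$ be a finite set of places containing $p$ and $\infty$, and let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. Let $K_0/\Q$ be a finite Galois subextension, and put $\Q_{\Sigma,j}=\Q(\mu_{p^j},(\Z[1/\Sigma]^\times)^{1/p^j})$. Fix $\sigma\in G_\Sigma$ acting trivially on every $\Q_{\Sigma,j}$.

Call a prime $\ell\notin\Sigma$ \emph{$j$-adapted} if its Frobenius class in $K_0\Q_{\Sigma,j}$ is that of $\sigma$. For such $\ell$ choose a surjection $\chi_\ell:G_\Q\to\Z/p^j\Z$ of conductor $\ell$. It is trivial on the decomposition groups at $\Sigma$, since every element of $\Z[1/\Sigma]^\times$ is a $p^j$-th power modulo $\ell$.

Let $R$ be a finite commutative ring which is free over $\Z/p^n\Z$, with $n\leqslant j$. Let $D$ be a finite free $R$-module with an action of $\Gal(K_0/\Q)$, and put $D'=\Hom_R(D,R(1))$. Let $D_\ell$ be the module $D\oplus tD=D\otimes R[t]/(t^2)$, with the action twisted by $1+\chi_\ell t$. Locally at $\Sigma$ it is the sum of two copies of $D$.

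\begin{prop}\label{prop:sym}
Let $a\in H^1(G_\Sigma,D)$ and $b\in H^1(G_\Sigma,D')$, with $b(\sigma)\in(\sigma-1)D'$. Suppose that for all but finitely many $j$-adapted $\ell$, the class $a$ lifts to a class in $H^1(G_{\Sigma\cup\{\ell\}},D_\ell)$ whose two components at each $v\in\Sigma$ have zero cup product with ${\rm res}_v(b)$. Then
\begin{equation}\label{eq:sym}
\langle a(\gamma),b(\gamma')\rangle=\langle a(\gamma'),b(\gamma)\rangle
\end{equation}
for all $\gamma,\gamma'\in G_{K_0(\mu_{p^\infty})}$.
\end{prop}

\begin{proof}
Fix cocycles $a$ and $b$. The class of $a\cup b$ is locally trivial at $\Sigma$, and $\Z[1/\Sigma]$ is principal. So $a\cup b=d\epsilon$ for a cochain $\epsilon$ of $G_\Sigma$ with values in $R(1)$. Write $b(\sigma)=(\sigma-1)\beta$.

Let $\kappa$ be either $1$ or $\gamma\gamma'\gamma^{-1}\gamma'^{-1}$. It acts trivially on $K_0\Q_{\Sigma,j}$, and $a(\kappa)=b(\kappa)=0$. By Chebotarev's theorem, choose a $j$-adapted $\ell$ for which $a$ lifts, and whose Frobenius agrees with $\sigma\kappa$ in a finite quotient through which $a$, $b$ and $\epsilon$ factor. Write the lift as $a+ta_1$, so that $da_1=-\chi_\ell\cup a$. Then
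\[
\chi_\ell\cup\epsilon-a_1\cup b
\]
is a $2$-cocycle of $G_{\Sigma\cup\{\ell\}}$ with values in $R(1)$. Its invariants at $\Sigma$ vanish by hypothesis, so by reciprocity its invariant at $\ell$ vanishes too. At $\ell$ we have $b=d\beta$, and the cocycle is cohomologous to $\chi_\ell\cup(\epsilon+a\cup\beta)$. Here $\epsilon+a\cup\beta$ is an unramified cocycle and $\chi_\ell$ is totally ramified. Hence $\epsilon+a\cup\beta$ vanishes on Frobenius:
\[
\epsilon(\sigma\kappa)+\langle a(\sigma),\sigma\beta\rangle=0.
\]
Comparing the two choices of $\kappa$, we find that $\epsilon(\sigma\kappa)=\epsilon(\sigma)$ for the commutator $\kappa$. Finally $d\epsilon=a\cup b$ gives $\epsilon(\sigma\kappa)-\epsilon(\sigma)=\epsilon(\kappa)=\langle a(\gamma'),b(\gamma)\rangle-\langle a(\gamma),b(\gamma')\rangle$.
\end{proof}

\begin{lem}\label{lem:graph}
Let $D$ and $D'$ be finite-dimensional irreducible representations of a group $\mathcal{G}$ over a field, with a perfect bilinear pairing between them. Let $\mathcal{H}$ be a normal subgroup of $\mathcal{G}$, and let $a:\mathcal{H}\to D$ and $b:\mathcal{H}\to D'$ be nonzero $\mathcal{G}$-equivariant homomorphisms satisfying {\rm(\ref{eq:sym})}. Then $b=\iota\circ a$ for a $\mathcal{G}$-isomorphism $\iota:D\to D'$.
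\end{lem}

\begin{proof}
The span of $(a,b)(\mathcal{H})$ in $D\oplus D'$ is $\mathcal{G}$-stable, so it surjects onto both factors. If it contains $(0,d')$, then (\ref{eq:sym}) shows that $d'$ is orthogonal to $D$, so $d'=0$. The same holds with the factors exchanged. Thus the span is the graph of an isomorphism.
\end{proof}

\subsection{Vanishing at every prime}

Let $S$ consist of $\infty$ and the primes dividing $N$.

\begin{thm}\label{thm:rational}
If $V$ is absolutely irreducible and $\mathscr{D}(1)\neq0$, then $\Sel(\Q,V')=0$.
\end{thm}

\begin{proof}
By Bogomolov's theorem \cite{Bog}, some $h\in G_\Q$ acts trivially on $V_g$ and by a scalar $\mu\in\Z_p^\times$ of infinite order on the Tate module of the abelian variety attached to $f$. Then $\cyc(h)=\mu^2$, and $h$ acts by $\mu$ on both $V$ and $V'$.

Let $F_1$ be the field cut out by $V_g$, $\varepsilon_f$ and $\cyc$, and let $F_2=\bigcup_jF_1\Q_{S,j}$. We claim that some $\sigma\in G_{F_2}$ has no eigenvalue $1$ on $V$. If not, the normal subgroup $G_{F_2}$ acts on $V_f$ unipotently, as it has determinant $1$, and so acts trivially. Conjugation by $h$ is multiplication by $\mu^2$ on $\Gal(F_2/F_1)$ and is trivial on its image in ${\rm GL}(V_f)$, so that image is finite. An open subgroup of $G_\Q$ then acts on $V_f$ by scalars. This is impossible, since the Hodge--Tate weights are distinct.

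Put $d=-\det(1-\sigma\mid T)\neq0$. Suppose that $b\in\Sel(\Q,T')$ is not torsion. After scaling, $b(\sigma)\in(\sigma-1)T'$, and $b$ is trivial at the places of $S$ other than $p$. By reciprocity, ${\rm res}_p(b)$ is orthogonal to ${\rm res}_p(z_\Q)$. Theorem~\ref{thm:ERL} shows that $\exp^*({\rm res}_p(z_\Q))$ is a nonzero multiple of $u$. Hence ${\rm res}_p(b)$ is orthogonal to all of $(\exp^*)^{-1}(Lu)$.

Take $R=\ro/p^n$, $D=T/p^n$, $K_0=\Q(D)$, $\Sigma=S$ and $j=n$. Let $\ell\nmid c$ be $n$-adapted, and let $F$ be the field cut out by $\chi_\ell$. By Shapiro's lemma and Lemma~\ref{lem:norm}, $z_F$ gives a lift of $d\cdot z_\Q\bmod p^n$ to $D_\ell$. Its components at $p$ are combinations of localizations of conjugates of $z_F$, so by Theorem~\ref{thm:ERL} they are orthogonal to $b$. Thus Proposition~\ref{prop:sym} applies for every $n$, and $z_\Q$ and $b$ satisfy (\ref{eq:sym}) on $\mathcal{H}=G_{\Q(T,\mu_{p^\infty})}$.

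The element $h$ is central in $G_\Q/\mathcal{H}$, so $H^1(G_\Q/\mathcal{H},-)$ vanishes on $V$ and $V'$, and restriction to $\mathcal{H}$ is injective. Lemma~\ref{lem:graph} now gives an isomorphism $V\simeq V'$ carrying $z_\Q$ to $b$. But $b$ lies in $H^1_f$ at $p$ and $z_\Q$ does not, a contradiction.
\end{proof}

\subsection{Fitting ideals}

Admissible fields are defined as in the Introduction, with $N_0$ in place of $N_AN_\varrho$.

\begin{thm}\label{thm:fitting}
Suppose that $p\nmid2N_0$, that $\overline T$ is absolutely irreducible, and that $\Omega$ is $p$-integral. Let $F$ be admissible and $\Lambda=\ro[\Gal(F/\Q)]$. Then $\theta_F\in{\rm Fitt}_\Lambda(\Sel(F,V/T)^\vee)$.
\end{thm}

The proof occupies the rest of this section. Let $k=\ro/\varpi$. Choose $c\equiv-1\pmod p$ prime to the conductor of $F$, so that Lemma~\ref{lem:integral} applies.

\begin{lem}\label{lem:sigma}
There is $\sigma\in G_{\Q(\mu_p)}$, of order prime to $p$, such that $\sigma-1$ is invertible on $\overline T$.
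\end{lem}

\begin{proof}
Inertia at $p$ acts trivially on $V_g$. On the semisimplification of $T_f^*/\varpi$ it acts either by the two fundamental characters of level two, or by $1$ and $\cyc$ \cite[Thms.~2.5, 2.6]{Edi}. In the first case take an element with both eigenvalues $-1$.

In the second case take $\tau$ in inertia with eigenvalues $1$ and $-1$. The stabilizers of its two eigenlines are proper subgroups of $G_\Q$, so some $\gamma$ lies in neither. Then $\tau-\gamma\tau\gamma^{-1}$ is invertible on $T_f^*/\varpi$, and we take $\tau\gamma\tau^{-1}\gamma^{-1}$. In both cases the chosen element fixes $\mu_p$ and $V_g$, and its prime-to-$p$ part has the required properties.
\end{proof}

This $\sigma$ acts trivially on every $\Q_{\Sigma,j}$. Let $F'\supseteq F$ be an admissible field, put $\cA=\ro[\Gal(F'/\Q)]$, and let $\Sigma$ consist of $S$ and the primes ramified in $F'$. Let $G_\Q$ act on $\cA$ by the inverse of the tautological character. At the primes ramified in $F'$, all local cohomology of $\overline T$ and of its Tate dual vanishes.

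Let $C$ be the Selmer complex \cite{Nek} of $T\otimes\cA$ over $G_\Sigma$, with local conditions $H^1_f(\Q_v,T)\otimes\cA$ in degree $1$ at the finite places $v\in S$. Define $C^+$ in the same way, replacing $H^1_f(\Q_p,T)$ by the preimage of $Lu$ under $\exp^*$. These complexes are perfect, and compatible with base change to the group ring of a subfield. The local conditions are saturated, so $H^1(C\otimes^{\mathbf{L}}X)$ is the corresponding Selmer group of $T\otimes X$ for any $\cA$-module $X$. For finite $X$, Poitou--Tate duality identifies $H^2(C\otimes^{\mathbf{L}}X)^\vee$ with the Selmer group of the Tate dual, for the orthogonal conditions. The same holds for $C^+$.

As $\overline T$ is irreducible, $C\otimes^{\mathbf{L}}k$ has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero, since $H^1(\Q_p,V)/H^1_f(\Q_p,V)$ and the minus part of $V$ under complex conjugation both have dimension $2$. Therefore
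\[
C=[\cA^d\xrightarrow{\ B\ }\cA^d],\qquad C^+=[\cA^{d+1}\xrightarrow{\ B^+\ }\cA^d],
\]
where $d=\dim_kH^1(C\otimes^{\mathbf{L}}k)$ is independent of $F'$, and $B^+$ is $B$ with one more column. Suppose that the conductor of $F'$ is prime to $c$. Theorem~\ref{thm:ERL} then says that $z_{F'}\in\ker B^+$, with last coordinate
\begin{equation}\label{eq:last}
\alpha\,(c^2-c\sigma_c^2)\,\theta_{F'}.
\end{equation}
Here $\alpha\neq0$ is independent of $F'$, and after scaling $\mathbf{y}$ we may assume $\alpha\in\ro$.

Fix a nonprincipal ultrafilter on the positive integers; ``almost all $n$'' will refer to it. A \emph{datum} of length $r$ consists of primes $\ell_{i,n}\nmid c$, for $1\leqslant i\leqslant r$ and $n\geqslant1$, and of matrices $B_n,B_n^+$ for the fields $FF_n$, where $F_n$ is cut out by the characters $\chi_{\ell_{i,n}}$ of order $p^n$. We build data inductively from $r=0$. To \emph{extend} a datum, choose for each $n$ a prime $\ell_{r+1,n}$ which is $n$-adapted for $K_0=\Q(\overline T)F_n$ and the set $\Sigma$ attached to $FF_n$. Then choose the new matrices to lift the old ones.

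The group ring of $FF_n$ is a quotient of the compact ring $\cR=\Lambda[[t_1,\dots,t_r]]$, with $G_F$ acting through $\prod_i(1+t_i)^{\chi_{\ell_{i,n}}}$. Taking limits along the ultrafilter gives matrices $\mathbf{B}$ and $\mathbf{B}^+$ over $\cR$. Write $\overline{\mathbf{B}}$ and $\overline{\mathbf{B}}{}^+$ for their images over $\overline{\cR}=k[[t_1,\dots,t_r]]$.

\begin{lem}\label{lem:patch}
Let $\mathsf{B}$ be $\overline{\mathbf{B}}$ or $\overline{\mathbf{B}}{}^+$, and let $\mathfrak{p}\subseteq\overline{\cR}$ be a nonmaximal prime ideal. Suppose that $w\in\ker\mathsf{B}$ is nonzero modulo $\mathfrak{p}$, and that $w$ lifts to the corresponding kernel for every extension of the datum. Then $\mathsf{B}$ has rank $d$ modulo $\mathfrak{p}$.
\end{lem}

\begin{proof}
Otherwise there is a nonzero row vector $w'$ over $\overline{\cR}/\mathfrak{p}$ with $w'\mathsf{B}=0$. Let $R$ be a finite quotient of $\overline{\cR}/\mathfrak{p}$. For almost all $n$, $R$ is a quotient of $k[\Gal(F_n/\Q)]$, and the $n$-th matrix agrees with $\mathsf{B}$ over $R$. So $w$ and $w'$ define classes $a_n$ and $b_n$ in the Selmer groups of $D=\overline T\otimes R$ and $D'$, for orthogonal local conditions.

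For almost all $n$, the class $a_n$ lifts to the Selmer group of $D_\ell$ for every $n$-adapted $\ell\nmid c$. Indeed, a sequence of counterexamples would give an extension of the datum to which $w$ does not lift. Proposition~\ref{prop:sym} therefore gives (\ref{eq:sym}) for $a_n$ and $b_n$ on $\mathcal{H}_n=G_{\Q(\overline T,\mu_{p^\infty})F_n}$.

Let $\mathcal{G}=\prod_nG_\Q$ and $\mathcal{H}=\prod_n\mathcal{H}_n$, and let $\mathcal{K}$ be the fraction field of $\overline{\cR}/\mathfrak{p}$. Pass to the limit over $n$ and then over $R$. We obtain irreducible representations $\overline T\otimes\mathcal{K}$ and $\overline{T'}\otimes\mathcal{K}$ of $\mathcal{G}$, and equivariant homomorphisms $a$ and $b$ from $\mathcal{H}$ to them which satisfy (\ref{eq:sym}).

Choose $i$ with $t_i\notin\mathfrak{p}$, and let $\tau_n$ be an inertia element at $\ell_{i,n}$ on which $\chi_{\ell_{i,n}}$ is $1$. It is central in $G_\Q/\mathcal{H}_n$, and acts by $1+t_i$ on $D$ and by $(1+t_i)^{-1}$ on $D'$. So $t_i$ kills the kernels of restriction to $\mathcal{H}_n$. As $t_iw$ and $t_iw'$ are nonzero in some $R$, both $a$ and $b$ are nonzero. By Lemma~\ref{lem:graph} the two representations are isomorphic. The action of $(\tau_n)_n$ then gives $(1+t_i)^2=1$ in $\mathcal{K}$, which is false since $p$ is odd.
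\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fitting}]
We may assume $d\geqslant1$. Choose a datum of length at least $2$ for which the rank $\rho$ of $\overline{\mathbf{B}}$ is maximal. If $\rho<d$, Cramer's rule gives a nonzero vector in $\ker\overline{\mathbf{B}}$ whose nonzero entries are minors of size $\rho$, up to sign. By maximality, the same formula lifts it to every extension. This contradicts Lemma~\ref{lem:patch} for $\mathfrak{p}=0$. Hence $\det\overline{\mathbf{B}}\neq0$ for this datum and all its iterated extensions. Let $\overline{\cR}_0$ be its power series ring.

For such an extension let $\Delta=(\Delta_1,\dots,\Delta_{d+1})\in\ker\mathbf{B}^+$ be the vector of signed maximal minors, with $\Delta_{d+1}=\det\mathbf{B}$. Let $\mathfrak{d}$ be the greatest common divisor of their images $\overline\Delta_i$ in the factorial ring $\overline{\cR}$. Choose the extension so that the image of $\mathfrak{d}$ in $\overline{\cR}_0$ vanishes to the least possible order. On extending once more, the new divisor specializes to a divisor of $\mathfrak{d}$, and by minimality the quotient is a unit. So $w=\overline\Delta/\mathfrak{d}$ lifts to every extension. If $\mathfrak{p}$ is generated by an irreducible factor of $\mathfrak{d}$, then $w$ is nonzero modulo $\mathfrak{p}$, while $\overline{\mathbf{B}}{}^+$ has rank less than $d$. This contradicts Lemma~\ref{lem:patch}. Therefore $\mathfrak{d}$ is a unit.

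By prime avoidance, some $\cR$-linear combination $\Delta'$ of the $\Delta_i$ has image in $\overline{\cR}$ coprime to $\det\overline{\mathbf{B}}$. By the local criterion for flatness \cite[Thm.~22.5 and its Corollary]{Mat}, $\cR/(\det\mathbf{B})$ is flat over $\Lambda$, and $\Delta'$ is not a zero divisor in it. Thus neither is $\alpha\Delta'$.

Let $\mathbf{z}\in\ker\mathbf{B}^+$ be the limit of the classes $z_{FF_n}$. By (\ref{eq:last}) and Lemma~\ref{lem:integral}, its last coordinate is $\alpha\boldsymbol{\theta}$ with $\boldsymbol{\theta}\in\cR$. Cramer's rule gives $\alpha\boldsymbol{\theta}\Delta_i=\mathbf{z}_i\det\mathbf{B}$ for all $i$. So $\alpha\Delta'\boldsymbol{\theta}$ is divisible by $\det\mathbf{B}$, and hence so is $\boldsymbol{\theta}$.

Now set $t_1=\dots=t_r=0$. The factors $Q_{\ell_{i,n}}$ of Lemma~\ref{lem:norm} are units of $\Lambda$, by the choice of $\sigma$. Hence $\boldsymbol{\theta}$ specializes to a unit times $\theta_F$. The matrix $\mathbf{B}$ specializes to the matrix $B$ of $F$, whose kernel on $(\Lambda\otimes L/\ro)^d$ is $\Sel(F,V/T)$. So $\det B$ generates the Fitting ideal of the dual, and it divides $\theta_F$.
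\end{proof}

\section{Applications}

By \cite{KW}, an odd irreducible $\varrho$ is isomorphic to $V_g$ for a newform $g$ of weight one, and $V_p(A)\otimes L$ is a sum of representations $V_f^*$ with $f$ of weight two.

\subsection{Proof of Theorem B}

Since $A[p]$ is irreducible and $p\nmid2N_A$, there is a parametrization $\phi:X_1(N_A)\to A$ whose Manin constant is a $p$-adic unit \cite[Cor.~4.1]{Maz}. Take $\Omega=\Omega_A$. For a cusp form $h$ we then have $\phi_*(h\,dq/q)=\lambda_{N_A}(h)\,\omega_A$ up to this unit. The map $\phi_*$ is pullback along $A\to J_1(N_A)$, which extends to N\'eron models. So $\Omega_A$ is $p$-integral.

Stable lattices in $V$ are unique up to scaling, so Theorem~\ref{thm:fitting} gives the assertion on Fitting ideals. For $F=\Q$ this is the inequality, as $\theta_\Q=\mathscr{D}(1)/\Omega_A$. Finally, $\Sel(F,V/T)^\vee$ surjects onto $\ro^r$ with trivial action, whose Fitting ideal is the $r$-th power of the augmentation ideal. \qed

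\subsection{Proof of Theorem A}

We first treat a pair of newforms.

\begin{thm}\label{thm:fg}
If $\mathscr{D}(1)\neq0$, then $\Sel(\Q,V/T)$ is finite for every $p$ and every isomorphism $\bC\simeq\overline\Q_p$. It is zero when $p$ lies outside a finite set depending only on $f$ and $g$.
\end{thm}

\begin{proof}
If $f$ does not have CM, then $V_f$ is absolutely irreducible on every open subgroup \cite{Rib}, so $V$ is absolutely irreducible. If $V_f$ is induced from a character $\varphi$ of an imaginary quadratic field $K$, the same conclusion holds unless $V_g\vert_{G_K}$ is a sum of two characters.

In this last case $V=V_{f_1}^*\oplus V_{f_2}^*$ for two CM newforms of weight two, and $T$ splits accordingly for almost all $p$. Both $L(f_i,1)$ are nonzero. Kato \cite[Thm.~14.2]{Kato} has shown that the Selmer group of such a form is finite for all $p$ and zero for almost all $p$, as required.

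So assume that $V$ is absolutely irreducible. Replacing $(f,g)$ by $(f^*,g^*)$ exchanges $V$ with $V'$ and conjugates $\mathscr{D}(1)$. Theorem~\ref{thm:rational} therefore gives $\Sel(\Q,V)=0$, and hence $\Sel(\Q,V/T)$ is finite.

The representation $V$ occurs in the Tate module of an abelian variety $J/\Q$ independent of $p$. By Faltings' theorem \cite[Thm.~2.7]{Del}, for almost all $p$ the image of $\Z_p[G_\Q]$ in ${\rm End}(T_pJ)$ is the commutant of ${\rm End}(J)$. For almost all $p$ this is a product of matrix algebras over unramified extensions of $\Z_p$, so $\overline T$ is absolutely irreducible. Fix $\Omega$ independently of $p$. It is $p$-integral for almost all $p$, and the nonzero algebraic number $\theta_\Q$ is a $p$-adic unit for almost all $p$. For these primes Theorem~\ref{thm:fitting} gives $\Sel(\Q,V/T)=0$.
\end{proof}

Suppose that $L(A/\Q,\varrho,1)\neq0$. Then Theorem~\ref{thm:fg} applies to $g$ and to each newform $f$ occurring in $A$, and for almost all $p$ the lattice $T_p(A)\otimes\ro$ is a direct sum of lattices in the $V_f^*$. The restriction map
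\[
\Sel(\Q,A[p^\infty]\otimes T_\varrho^*)\longrightarrow\Sel_{p^\infty}(A/F_\varrho)^\varrho
\]
has finite kernel and cokernel, and is bijective for $p\nmid[F_\varrho:\Q]$. So its target is finite for all $p$ and zero for almost all $p$. Taking $\varrho$-parts in the descent sequence
\[
0\longrightarrow A(F_\varrho)\otimes\Q_p/\Z_p\longrightarrow\Sel_{p^\infty}(A/F_\varrho)\longrightarrow\sha(A/F_\varrho)[p^\infty]\longrightarrow0
\]
is exact up to finite groups, and exact for $p\nmid[F_\varrho:\Q]$. This proves Theorem~A for odd $\varrho$.

Finally, let $A$ be an elliptic curve with $V_p(A)={\rm Ind}_K^\Q\varphi$, and let $\varrho$ be even and dihedral. Some involution $\iota\in{\rm PGL}_2(\bC)$ centralizes the projective image of $\varrho$. Multiply the projective representation by $\iota$ outside $G_K$, and lift the result, by Tate's theorem, to an Artin representation $\varrho'$. Then $\varrho'$ is odd, and $\varrho\vert_{G_K}=\varrho'\vert_{G_K}\otimes\chi$ for a character $\chi$ of finite order. Hence
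\[
V_p(A)\otimes\varrho^*\simeq{\rm Ind}_K^\Q(\varphi\chi^{-1})\otimes\varrho'^*,
\]
and the first factor on the right comes from a newform of weight two. We conclude as before, using Theorem~\ref{thm:fg} if $\varrho'$ is irreducible and Kato's theorem if it is not. \qed

\end{document}
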